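\documentclass{amsart}
\usepackage[mathcal]{euscript}
\usepackage{amssymb,amsmath,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbf{Z}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cobar}{\mathbf{\Omega}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Free}{\mathrm{Free}}
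\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\cCAlg}{\mathrm{cCAlg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
We prove that, for any pointed path connected space $(X,b)$, the cobar construction on the integral singular chains of $X$, considered as an $E_\infty$-bialgebra, functorially determines the based loop space of $X$ with its multiplication, and hence the homotopy type of $X$. No hypothesis on the fundamental group and no finiteness hypothesis is needed. We deduce this from the following statement: the functor of integral chains from the $\infty$-category of nilpotent spaces to $E_\infty$-coalgebras has a left inverse defined on the full subcategory spanned by its image. This removes the finite type hypothesis from Mandell's integral theorem and extends it to diagrams. We compute the space of bialgebra maps between two cobar constructions. We also settle the conjecture of Rivera, Wierstra, and Zeinalian that the integral simplicial coalgebra of chains, up to $\Omega$-quasi-isomorphism, determines the homotopy type: it is true for zig-zags of flat coalgebras and false if flatness is dropped.
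\end{abstract}

\title[The cobar construction and integral homotopy types]{Integral chains, the cobar construction, and the homotopy type of an arbitrary space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In order to compute the homology of a based loop space, Adams introduced in \cite{Ada56} the cobar construction $\cobar$, which turns a connected differential graded (dg) coalgebra into a dg algebra. He showed that the cobar construction on the chains of a simply connected space models the chains on its loop space. Rivera and Zeinalian removed the hypothesis on the fundamental group \cite[Corollary 9.2]{RZ18}: for any pointed path connected space $(X,b)$, the dg algebra $\cobar Q_\Delta(\Sing(X,b))$ is weakly equivalent to the singular chains on the Moore loop space $\Omega^M_bX$. Here $Q_\Delta(\Sing(X,b))$ is the coalgebra of normalized singular chains with vertices at $b$. Medina-Mardones and Rivera then proved that this equivalence respects $E_\infty$-coalgebra structures compatible with the products \cite{MR24}, so that it is an equivalence of \emph{$E_\infty$-bialgebras}. All of these theorems compare the cobar construction with the chains on the loop space.

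In this article we show that over the integers the cobar construction recovers the loop space itself. We construct a functor $\beta$ from the full subcategory of $E_\infty$-bialgebras spanned by these cobar constructions to pointed spaces, together with a natural equivalence
\[
\beta\big(\cobar Q_\Delta(\Sing(X,b))\big)\simeq X
\]
for every pointed path connected space $(X,b)$ (Theorem \ref{main}). In particular, two such spaces are weakly homotopy equivalent if and only if their cobar constructions are equivalent as $E_\infty$-bialgebras. We also determine the space of all bialgebra maps between two cobar constructions. The cobar functor turns out to be faithful and not full, and it becomes fully faithful once a trivialization of a Frobenius action is recorded.

The components of a loop space are nilpotent, and the main step is a theorem about nilpotent spaces. Mandell proved in \cite{Man06} that the $E_\infty$-algebra of integral cochains determines a nilpotent space of finite type, by constructing a retraction on sets of homotopy classes of maps. He suggested that the finite type hypothesis might be dropped by using coalgebras. Bachmann and Burklund accomplished this over $\overline{\F}_p$ for $p$-complete spaces \cite{BB24}. We prove the integral statement, with a retraction which is a functor of $\infty$-categories (Theorem \ref{retraction}). Coherence is what allows us to apply it to the nerve of a loop space and so to reach arbitrary fundamental groups.

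A map of connected coalgebras is an \emph{$\Omega$-quasi-isomorphism} if it induces a quasi-isomorphism of cobar constructions. Rivera, Wierstra, and Zeinalian conjectured in \cite{RWZ22} that two $0$-reduced Kan complexes are homotopy equivalent if their simplicial cocommutative coalgebras of integral chains are joined by a zig-zag of $\Omega$-quasi-isomorphisms. They established the analogue over a field, and treated the integral case for zig-zags of projective coalgebras when the universal covers are of finite type. We prove the conjecture for all $0$-reduced Kan complexes and all zig-zags of flat coalgebras (Theorem \ref{flat}). We show that it is false without flatness (Proposition \ref{nonflat}).

The same authors made the corresponding conjecture for $E_\infty$-coalgebras, without fixing an operad. We prove it for zig-zags of flat coalgebras whose cobar constructions carry compatible $E_\infty$-bialgebra structures (Corollary \ref{zigzag}). Without a condition of this kind it fails for every $E_\infty$-operad which is cofibrant under the associative operad and lies over the surjection operad (Proposition \ref{naive}). We do not decide the case of flat coalgebras over the surjection or Barratt--Eccles operad itself with no further condition.

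Our proof follows Mandell's strategy of gluing rational and $p$-adic information along an arithmetic square. Two difficulties have to be overcome.

1) Without finite type, completion does not commute with tensor products, so the corner of the square in which the gluing takes place is not obtained by an ordinary change of coefficients. We replace a coalgebra $C$ by the functor $M\mapsto\map(C,M)$ of cochains with all bounded coefficients. This is an algebra in a functor category which also contains the completed coefficient rings. The category is a variant of the solid modules of Clausen and Scholze \cite{Sch19}. The use of pro-objects and polynomial functors to pass to infinite rank is an idea of \cite{BB24}.

2) The completion of a space is recovered as the space of points of its chains with values in the Witt vectors of the fields $\overline{\F}_p$. The gluing requires a map from these points to the points with values in the finite ad\`eles $\bA$. This map must be coherently natural for all maps of coalgebras, including those which do not come from maps of spaces, and there is no ring map to induce it. We choose a Witt vector $t$ on which the Frobenius acts by $t\mapsto t+1$. We show that the Witt points lift, uniquely as a Frobenius equivariant family, to points with values in $\bA[t]$, and then we set $t=0$.

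In section 2 we fix notation and state the results we quote. In section 3 we construct the cochain functor, and in section 4 we compute it on Eilenberg--Mac Lane spaces of arbitrary rank. Section 5 contains the theorem on nilpotent spaces. In section 6 we apply it to the cobar construction, and in section 7 we turn to the conjectures of \cite{RWZ22}.

Other integral models are known for restricted classes of spaces: Yuan's for finite simply connected spaces \cite{Yua23} and Horel's for nilpotent spaces of finite type \cite{Hor24}. The idea of restoring fullness by trivializing a Frobenius action is central to \cite{Yua23}. A recent preprint of Stelzer \cite{Ste26} studies Bousfield local spaces by means of flat simplicial coalgebras which are pointed in the sense of coalgebra theory. We impose no pointedness condition, and we retain the fundamental group, which Bousfield localization in general does not.

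\section{Preliminaries}

Denote by $\cS$ the $\infty$-category of spaces and by $\cD$ the derived $\infty$-category of $\Z$, graded homologically. Our reference for higher algebra is \cite{Lur17}. We write $\Map$ for mapping spaces and $\map$ for mapping spectra, and we pass to a larger universe when forming categories of ind-objects or of functors.

Let $\cCAlg$ be the $\infty$-category of $E_\infty$-coalgebras in $\cD$. Its colimits are computed in $\cD$, its product is the tensor product, and its terminal object is $\Z$. The chains functor $\Z[-]:\cS\to\cCAlg$ is the unique colimit preserving functor sending a point to $\Z$. It preserves finite products and has right adjoint $\Map(\Z,-)$. An \emph{$E_\infty$-bialgebra} is a monoid object of $\cCAlg$. We identify monoids with their nerves, so that $E_\infty$-bialgebras form a full subcategory of the simplicial objects of $\cCAlg$. A topological monoid $G$, with nerve $G^\bullet$, gives an $E_\infty$-bialgebra $\Z[G^\bullet]$.

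We call a space \emph{nilpotent} if each of its components is nilpotent. Let $\Nil\subset\cS$ be the full subcategory of nilpotent spaces and $\Nil^0$ that of connected ones. For $X\in\Nil^0$ let $X^\wedge_p$ be the $p$-completion and put $\widehat X=\prod_pX^\wedge_p$. Both spaces are connected and nilpotent. The map $X\to X^\wedge_p$ is the localization with respect to mod $p$ homology, the map $X\to\widehat X$ is a mod $p$ homology equivalence for every $p$, and completion preserves finite products \cite{BK72,MP12}. For $X\in\Nil$ we define $\widehat X$ one component at a time. If $F$ is a free abelian group, then the completion of $K(F,n)$ is $K(\widehat F,n)$, where $\widehat F=\lim_N F/NF$. The group $\widehat F$ has no nonzero divisible subgroup and $\widehat F/F$ is uniquely divisible. We write $LX$ for the free loop space.

\begin{theorem}[{\cite[Theorem 1.2]{BB24}}]\label{BB}
Let $k$ be a separably closed field of characteristic $p>0$. The functor $k[-]$ from $p$-complete nilpotent spaces to $E_\infty$-coalgebras over $k$ is fully faithful. In particular, for $X\in\Nil^0$ the map $X\to\Map(k,k[X])$ is the $p$-completion.
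\end{theorem}

A simplicial set is \emph{$0$-reduced} if it has one vertex, and a simplicial or dg coalgebra is \emph{connected} if it is $\Z$ in degree $0$. We write $Q_\Delta$ for normalized integral chains with the Alexander--Whitney coproduct, both for simplicial sets and for simplicial coalgebras. The cobar construction of a connected dg coalgebra $C$ is the tensor algebra $\cobar C=\bigoplus_{r\ge0}(s^{-1}\overline C)^{\otimes r}$ with its usual differential. \emph{Flat} means degreewise flat over $\Z$.

Let $\cO$ be the $E_\infty$-operad $U(\mathcal M)$ of \cite{Med20}. It is non-negatively graded and degreewise free, $\cO(0)=\Z$, and its map to the commutative operad is a quasi-isomorphism in each arity.

\begin{theorem}\label{cobar}
\begin{enumerate}
\item \cite[Propositions 8.1 and 8.2]{RZ18} A weak equivalence of $0$-reduced Kan complexes induces an $\Omega$-quasi-isomorphism on $Q_\Delta$.
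\item \cite{MR24} The tensor product of complexes lifts to a monoidal structure on $\cO$-coalgebras, and cubical singular chains lift to a lax monoidal functor $S^\square$ from topological spaces to $\cO$-coalgebras. The functor $\cobar Q_\Delta$ lifts to a functor from $0$-reduced simplicial sets to monoids in $\cO$-coalgebras. Adams' map
\[
\theta:\cobar Q_\Delta(\Sing(X,b))\to S^\square(\Omega^M_bX)
\]
is a natural quasi-isomorphism of such monoids.
\end{enumerate}
\end{theorem}

Finally, let $\Free$ be the category of free abelian groups. Let $P$ be a functor from $\Free$ to abelian groups such that $P(\Z^{(I)})=\colim P(\Z^J)$ for every set $I$, the colimit being over the finite subsets $J\subset I$. The coordinate projections give a splitting, natural in $P$,
\begin{equation}\label{cross}
P(\Z^{(I)})\cong\bigoplus_{J\subset I\text{ finite}}\mathrm{cr}_{|J|}P,
\end{equation}
where $\mathrm{cr}_dP$ is the $d$-th cross effect of \cite{EM54} evaluated on $d$ copies of $\Z$. We call $P$ \emph{polynomial} if moreover $\mathrm{cr}_dP=0$ for all large $d$. Each $\mathrm{cr}_d$ is exact, so polynomial functors are closed under kernels, cokernels, and extensions. They are closed under $\otimes$ and $\mathrm{Tor}$, since the summands indexed by $J$ and $J'$ contribute only to the summand indexed by $J\cup J'$.

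\section{The cochain functor $h:\cCAlg_{\ge0}^{op}\to\CAlg(\cV)$}

We perform one construction for three pairs $\cT^b\subset\cT$:
\begin{enumerate}
\item[(a)] $\cT=\cD$, and $\cT^b$ consists of the complexes with bounded homology;
\item[(b)] the same over a field $k$;
\item[(c)] $\cT=\mathrm{Fun}(\Free,\cD)$, and $\cT^b$ consists of the functors which have finitely many nonzero homology functors, all of them polynomial.
\end{enumerate}
In each case $\cT^b$ is stable, contains the unit, and is closed under truncations and tensor products. Hence $\Ind((\cT^b)^{op})$ is a stable presentably symmetric monoidal $\infty$-category. We denote it by $\cV$, $\cV_k$, and $\cV_{poly}$ respectively. Its objects are the exact functors from $\cT^b$ to spectra, and limits and colimits are computed pointwise.

For $C\in\cT$ put $h^C(M)=\map(C,M)$. The functor $h$ sends colimits to limits. It is lax symmetric monoidal, being the composite of $\cT^{op}\to\Ind(\cT^{op})$ with the right adjoint of $\Ind((\cT^b)^{op})\to\Ind(\cT^{op})$, and it is symmetric monoidal on $\cT^b$. Call $C$ \emph{admissible} if it is connective and every $\tau_{\le j}C$ lies in $\cT^b$. In cases (a) and (b) every connective object is admissible.

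\begin{lemma}\label{h}
\begin{enumerate}
\item If $C$ maps to a tower $\{C_j\}$ and the connectivity of $C\to C_j$ tends to infinity, then $\colim_jh^{C_j}\simeq h^C$.
\item On admissible objects $h$ is fully faithful and symmetric monoidal.
\item Let $f$ be the base change from (a) to (b), or the evaluation at a free abelian group from (c) to (a), and let $f_!$ be its extension to ind-objects. Then $f_!h^C\simeq h^{fC}$ as symmetric monoidal functors of admissible $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because each $M\in\cT^b$ is bounded above. By (1),
\[
\map(h^C,h^{C'})\simeq\lim_j\map(C',\tau_{\le j}C)\simeq\map(C',C).
\]
Applying (1) to the tower $\tau_{\le j}C\otimes\tau_{\le j}C'$ gives $h^C\otimes h^{C'}\simeq h^{C\otimes C'}$. This proves (2). For (3), the functor $f$ preserves $\cT^b$, so adjunction provides a monoidal transformation $f_!h^C\to h^{fC}$ which is an equivalence on $\cT^b$. By (1) both sides are the colimit of their values on the objects $\tau_{\le j}C$.
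\end{proof}

A connective coalgebra $C$ therefore gives a commutative algebra $h^C\in\CAlg(\cV)$. For a space $X$ we write $h^X=h^{\Z[X]}$. This algebra is the limit of the constant diagram on $X$ with value the unit.

There is a colimit preserving symmetric monoidal functor $\cD\to\cV$, $V\mapsto\underline V$, with $\underline V(M)=V\otimes M$. Its right adjoint is evaluation at $\Z$, and $(\underline V\otimes N)(M)=V\otimes N(M)$ for all $N\in\cV$. If the homology groups of $X$ are finitely generated, then the truncations of $\Z[X]$ are perfect, so $h^X\simeq\underline{C^*(X;\Z)}$ as algebras.

\begin{definition}
For $R\in\CAlg(\cV)$ and a connective coalgebra $C$, the space of \emph{$R$-points} of $C$ is
\[
\pt_R(C)=\Map_{\CAlg(\cV)}(h^C,R).
\]
We write $\pt_R(X)$ for $\pt_R(\Z[X])$. If $R$ is an $E_\infty$-algebra in $\cD$ we write $\pt_R$ for $\pt_{\underline R}$.
\end{definition}

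The space $\pt_R(C)$ preserves limits in the variable $R$. By Lemma \ref{h}(2) we have $\pt_\Z(C)\simeq\Map_{\cCAlg}(\Z,C)$, so there are natural maps $X\to\pt_\Z(X)\to\pt_R(X)$. If $X$ is pointed, we use them to point $\pt_R(X)$.

\begin{lemma}\label{field}
For a field $k$, the space $\pt_k(C)$ is naturally equivalent to the space of maps $k\to k\otimes C$ of $E_\infty$-coalgebras over $k$, compatibly with base change from $\Z$.
\end{lemma}

\begin{proof}
The right adjoint of $f_!:\cV\to\cV_k$ sends the unit to an algebra $R$ with $R(M)=k\otimes M$. The counit $\underline k\to R$ is an algebra map. It is an equivalence at $\Z$, hence at all free groups, hence everywhere. The claim follows by adjunction and Lemma \ref{h}(2) and (3).
\end{proof}

The Eilenberg--Moore theorem holds in $\cV$ without finiteness assumptions.

\begin{proposition}\label{EM}
If $E_b\to E\to B$ is a fiber sequence with $B$ simply connected, then $h^E\otimes_{h^B}\underline\Z\to h^{E_b}$ is an equivalence.
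\end{proposition}

\begin{proof}
Let $\mathcal L:B\to\cD$ be a local system of connective complexes. Then $h^{\colim\mathcal L}\simeq\lim_Bh^{\mathcal L}$ is an $h^B$-module, and there is a natural map
\[
h^{\colim\mathcal L}\otimes_{h^B}\underline\Z\to h^{\mathcal L_b}.
\]
If $\mathcal L$ is constant, the module is $h^B\otimes h^{\mathcal L_b}$ by Lemma \ref{h}(2), so the map is an equivalence. If $\mathcal L$ is bounded, it is a finite extension of shifts of its homology local systems. These are constant because $B$ is simply connected, so the map is again an equivalence. In general, by Lemma \ref{h}(1), both sides are the colimit of their values on $\tau_{\le j}\mathcal L$. Now take for $\mathcal L$ the chains on the fibers of $E\to B$.
\end{proof}

Call a functor $U:\Nil^0\to\cS$ \emph{convergent} if it preserves the point, fiber sequences with simply connected base, and limits $X\simeq\lim X_j$ of towers in which the connectivity of $X\to X_j$ tends to infinity. The inclusion $\Nil^0\subset\cS$ is convergent. Every $\pt_R$ is convergent by Proposition \ref{EM} and Lemma \ref{h}(1). Limits of convergent functors are convergent.

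\begin{lemma}\label{devissage}
A natural transformation between convergent functors is an equivalence if it is an equivalence on $K(F,n)$ for all free abelian groups $F$ and all $n\ge3$.
\end{lemma}

\begin{proof}
A free resolution $0\to F_1\to F_0\to A\to0$ exhibits $K(A,m)$ as the fiber of $K(F_1,m+1)\to K(F_0,m+1)$. So the transformation is an equivalence on $K(A,m)$ for all abelian groups $A$ and all $m\ge2$. A connected nilpotent space is the limit of a tower with $X_0=*$ in which $X_j$ is the fiber of a map $X_{j-1}\to K(A_j,m_j)$, where $m_j\ge2$ and $m_j\to\infty$.
\end{proof}

\begin{lemma}\label{components}
If a space $X$ has components $X_i$, then $\pt_\Z(X)\simeq\coprod_i\pt_\Z(X_i)$.
\end{lemma}

\begin{proof}
Let $I=\pi_0X$. Free abelian groups form a full symmetric monoidal subcategory of $\cD$ with discrete mapping spaces. So $\pt_\Z(I)$ is the set of group-like elements of $\Z I$, which is $I$. The map $h^I\to h^{\{i\}}$ is the projection onto a factor, and thus $h^X\otimes_{h^I}h^{\{i\}}\simeq h^{X_i}$. Hence $\pt_\Z(X_i)$ is the fiber of $\pt_\Z(X)\to I$ over $i$.
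\end{proof}

\section{Eilenberg--Mac Lane spaces of arbitrary rank}

We now transfer two classical computations from free abelian groups of finite rank to all free abelian groups. Write $e_F:\cV_{poly}\to\cV$ for the functor induced by evaluation at $F\in\Free$. It is symmetric monoidal and preserves colimits. The next lemma is our version of the polynomiality argument of \cite{BB24}.

\begin{lemma}\label{poly}
Let $N\in\cV_{poly}$. If $e_FN=0$ for all $F$ of finite rank, then $e_FN=0$ for all $F$.
\end{lemma}

\begin{proof}
Write $N=\colim_jh^{P_j}$ for a cofiltered diagram $\{P_j\}$ in $\cT^b$. Then $e_FN=0$ if and only if for every $j$ there is $j'\to j$ such that $P_{j'}(F)\to P_j(F)$ is null.

Given $j$, choose $d$ such that the cross effects of $H_*P_j$ vanish above $d$, and choose $j'$ as above for $F=\Z^d$. The map $H_*P_{j'}\to H_*P_j$ then vanishes on all cross effects. By \eqref{cross} it vanishes on every $F$. Repeat this with $j'$ in place of $j$ to obtain $j''$. Since $\Z$ has global dimension one, a composite of two maps in $\cD$ which are both zero on homology is null. So $P_{j''}(F)\to P_j(F)$ is null for every $F$.
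\end{proof}

Fix $n\ge1$. The functor $F\mapsto H_i(K(F,n))$ commutes with filtered colimits. Its $d$-th cross effect, for $d\ge1$, is $\widetilde H_i(K(\Z,n)^{\wedge d})$, which vanishes for $nd>i$. So $F\mapsto\Z[K(F,n)]$ is an admissible coaugmented coalgebra in $\mathrm{Fun}(\Free,\cD)$. By Lemma \ref{h} it defines an augmented algebra $\mathcal K_n\in\CAlg(\cV_{poly})$ with $e_F\mathcal K_n\simeq h^{K(F,n)}$.

The fundamental class $\Z[K(F,n)]\to F[n]$ is natural in $F$. It induces a map
\[
u_R:\pt_R(K(F,n))\to\Omega^\infty R(F[n]),
\]
natural in $R$. The composite of $u_\Z$ with $K(F,n)\to\pt_\Z(K(F,n))$ is the identity.

\begin{proposition}\label{KFn}
Let $F$ be any free abelian group and let $n\ge2$.
\begin{enumerate}
\item If $R$ is an algebra over $\underline\Q$, then $u_R$ is an equivalence.
\item If $R$ is an algebra over $\underline{\F_p}$, then $\Omega^{n+1}\pt_R(K(F,n))$ is contractible.
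\end{enumerate}
\end{proposition}

\begin{proof}
(1) The fundamental class gives a map $\Sym(h^{(-)[n]})\to\mathcal K_n$ from a free commutative algebra in $\cV_{poly}$. For $F$ of finite rank, $e_F$ sends it to the image in $\cV$ of the map $\Sym(F^\vee[-n])\to C^*(K(F,n);\Z)$. This is a rational equivalence by the computation of $H^*(K(F,n);\Q)$. Lemma \ref{poly}, applied to the rationalization of the cofiber, shows that $\Sym(h^{F[n]})\to h^{K(F,n)}$ is a rational equivalence for all $F$. Now map into $R$.

(2) For an augmented algebra $A$ let $\Sigma A=1\otimes_A1$, so that $\Map(\Sigma A,R)\simeq\Omega\Map(A,R)$. It suffices to prove that the unit map of $\Sigma^{n+1}h^{K(F,n)}$ is an equivalence modulo $p$. This map is obtained by applying $e_F$ to the unit map of $\Sigma^{n+1}\mathcal K_n$. By Lemma \ref{poly}, applied to the cofiber modulo $p$, we may assume $F=\Z^d$.

By Proposition \ref{EM} we have $\Sigma^{n-1}h^{K(F,n)}\simeq h^{K(F,1)}$. It remains to show that $\Sigma^2C^*(K(F,1);\F_p)\simeq\F_p$, where $\Sigma$ is now formed over $\F_p$. Put $V_m=F/p^mF$. Then
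\[
C^*(K(F,1);\F_p)\simeq\colim_mC^*(BV_m;\F_p),
\]
as one sees on cohomology. Since $V_m$ is a finite $p$-group, the Eilenberg--Moore spectral sequence of its path fibration converges \cite{Dwy74}, and $\Sigma C^*(BV_m;\F_p)\simeq\F_p^{V_m}$. The augmentation of $\F_p^{V_m}$ is the projection onto a factor, so $\Sigma\,\F_p^{V_m}\simeq\F_p$. Finally, $\Sigma$ commutes with the colimit.
\end{proof}

\section{The reconstruction functor $\rho:\cC\to\cS$}

Let $\cC\subset\cCAlg$ be the full subcategory of coalgebras equivalent to $\Z[X]$ for some $X\in\Nil$. Define $\cC^0\subset\cC$ in the same way from $\Nil^0$. In this section we construct a left inverse of $\Z[-]:\Nil\to\cC$.

Let $\Gamma$ be an infinite cyclic group with generator $\varphi$. It acts by the Frobenius on the Witt vectors $W(\overline\F_p)$ and on the quotients $W_{p,m}=W(\overline\F_p)/p^m$. Consider the following objects of $\CAlg(\cV)$:
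\[
\Zh=\prod_p\lim_m\underline{\Z/p^m},\qquad
\bW=\prod_p\lim_m\underline{W_{p,m}},\qquad
\bA=\underline\Q\otimes\Zh,\qquad
\bW_\Q=\underline\Q\otimes\bW .
\]
The value $\Zh(M)$ is the derived profinite completion of $M$. The arithmetic square of each $M$ therefore gives $\underline\Z\simeq\underline\Q\times_\bA\Zh$. The sequences
\[
0\to\Z/p^m\to W_{p,m}\xrightarrow{\varphi-1}W_{p,m}\to0
\]
are exact, and homotopy fixed points for $\Gamma$ are a finite limit. Hence $\Zh\simeq\bW^{h\Gamma}$ and $\bA\simeq\bW_\Q^{h\Gamma}$.

The next proposition is due to Mandell for spaces of finite type \cite{Man06}. The lifting from $\overline\F_p$ to its Witt vectors is closely related to a theorem of Riedel \cite[Theorem A]{Rie23}. We give a direct proof in our setting.

\begin{proposition}\label{witt}
For $X\in\Nil^0$ the map $X\to\pt_\bW(X)$ extends to a natural $\Gamma$-equivariant equivalence $\widehat X\simeq\pt_\bW(X)$, where $\Gamma$ acts trivially on $\widehat X$. Consequently $\pt_{\Zh}(X)\simeq L\widehat X$.
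\end{proposition}

\begin{proof}
Fix $p$ and put $k=\overline\F_p$. By Theorem \ref{BB} and Lemma \ref{field}, the map $X\to\pt_k(X)$ is the $p$-completion. Let $k\oplus k[i]$ denote the trivial square zero extension. We claim that $\pt_{k\oplus k[1]}(X)\to\pt_k(X)$ is an equivalence.

By Lemma \ref{devissage} we may take $X=K(F,n)$. Let $T_i$ be the fiber of $\pt_{k\oplus k[i]}(X)\to\pt_k(X)$ over the base point. Since $k\oplus k[i]\simeq k\times_{k\oplus k[i+1]}k$, we have $T_i\simeq\Omega T_{i+1}$. By Proposition \ref{KFn}(2), every $\Omega^{n+1}T_i$ is contractible. So $T_1\simeq\Omega^{n+1}T_{n+2}$ is contractible. As $\pt_k(X)$ is connected, the claim follows.

The square zero extension $W_{p,m+1}\to W_{p,m}$ is a pullback of the section $k\to k\oplus k[1]$; see \cite[Section 3]{Man06}. By the claim it induces an equivalence on points of $X$. Hence the map from $X$ to $\lim_m\pt_{W_{p,m}}(X)$ is the $p$-completion. This map is natural in $X$ and is equivariant for the trivial action on $X$, since it factors through $\pt_\Z(X)$. Applying the functor of $p$-completion identifies its target, naturally and equivariantly, with $X^\wedge_p$ carrying the trivial action. Take the product over $p$. The last statement follows on taking homotopy fixed points.
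\end{proof}

A map in $\cC^0$ need not respect these trivializations of the action. The proof of the next proposition uses only that a trivialization exists for each object.

\begin{proposition}\label{ell}
There is a natural transformation $\ell:\pt_\bW\to\pt_\bA$ of functors $\cC^0\to\cS$ whose composite with $\pt_{\Zh}\to\pt_\bW$ is homotopic to the transformation induced by $\Zh\to\bA$.
\end{proposition}

\begin{proof}
For each $p$ choose $t_p\in W(\overline\F_p)$ with $\varphi(t_p)=t_p+1$. This is possible because $\varphi-1$ is surjective. Let $\Gamma$ act on $\Z[t]$ by $\varphi(t)=t+1$. The ring maps $t\mapsto t_p$ define an equivariant map $\underline{\Z[t]}\to\bW$. Together with $\bA\to\bW_\Q$ it gives an equivariant map of $\bA$-algebras
\[
\bA[t]:=\bA\otimes\underline{\Z[t]}\longrightarrow\bW_\Q .
\]
The sequence $0\to\Q\to\Q[t]\xrightarrow{\varphi-1}\Q[t]\to0$ is exact, so $\bA\simeq\bA[t]^{h\Gamma}$. Hence $\bA[t]\to\bW_\Q$ is an equivalence on homotopy fixed points. It follows that for any space $Z$ with trivial action and any $C'\in\cC^0$, the map of spaces of equivariant maps
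\begin{equation}\label{lift}
\Map^\Gamma(Z,\pt_{\bA[t]}(C'))\to\Map^\Gamma(Z,\pt_{\bW_\Q}(C'))
\end{equation}
is an equivalence. Indeed, both sides are $\Map(Z,\pt_\bA(C'))$.

Let $P$ be a functor from $\cC^0$ to spaces with $\Gamma$-action, each of whose values is equivalent to a space with trivial action. The space of equivariant natural transformations from $P$ to a functor $P'$ is the limit of the spaces $\Map^\Gamma(P(C),P'(C'))$ over the twisted arrow category of $\cC^0$. By \eqref{lift}, every equivariant transformation $P\to\pt_{\bW_\Q}$ therefore has a contractible space of equivariant lifts to $\pt_{\bA[t]}$.

By Proposition \ref{witt} this applies to $P=\pt_\bW$. Let $\widetilde\ell:\pt_\bW\to\pt_{\bA[t]}$ be the lift of the transformation induced by $\bW\to\bW_\Q$. It also applies to $P=\pt_{\Zh}$ with the trivial action. The restriction of $\widetilde\ell$ to $\pt_{\Zh}$ and the transformation induced by $\Zh\to\bA\to\bA[t]$ lift the same transformation, so they are homotopic. Now forget the actions, and define $\ell$ by composing $\widetilde\ell$ with the map induced by the retraction $\bA[t]\to\bA$, $t\mapsto0$.
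\end{proof}

Define $\rho:\cC^0\to\cS$ as the pullback $\pt_\Q\times_{\pt_\bA}\pt_\bW$ formed using $\ell$. Proposition \ref{ell} gives a diagram of functors on $\cC^0$
\begin{equation}\label{squares}
\begin{CD}
\pt_\Z@>>>\rho@>>>\pt_\Q\\
@VVV@VVV@VVV\\
\pt_{\Zh}@>>>\pt_\bW@>{\ell}>>\pt_\bA .
\end{CD}
\end{equation}
The right square and the outer rectangle are cartesian, and so the left square is cartesian.

\begin{theorem}\label{retraction}
The functor $\rho$ extends to a functor $\rho:\cC\to\cS$ for which there are equivalences, natural in $X\in\Nil$,
\[
X\simeq\rho(\Z[X])\qquad\text{and}\qquad
\Map_{\cCAlg}(\Z,\Z[X])\simeq X\times_{\widehat X}L\widehat X .
\]
Under the second, the unit $X\to\Map_{\cCAlg}(\Z,\Z[X])$ is the inclusion of the constant loops.
\end{theorem}

\begin{proof}
Suppose first that $X$ is connected. We show that the composite $X\to\pt_\Z(X)\to\rho(\Z[X])$ is an equivalence. Both sides are convergent functors, so by Lemma \ref{devissage} we may take $X=K(F,n)$ with $n\ge3$.

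By Proposition \ref{KFn}(1), the map $\pt_\Q(X)\to\pt_\bA(X)$ is the evident map $K(F\otimes\Q,n)\to K(\widehat F\otimes\Q,n)$. By Proposition \ref{witt} we have $\pt_\bW(X)\simeq K(\widehat F,n)$, and $\pt_{\Zh}(X)\to\pt_\bW(X)$ is an isomorphism on $\pi_n$. So $\pi_n\ell$ is identified with the map induced by $\Zh\to\bA$. By the naturality of $u_R$ in $R$, this is the composite
\[
\widehat F\cong\pi_n\pt_{\Zh}(X)\xrightarrow{\ u\ }\Zh(F)=\widehat F\longrightarrow\widehat F\otimes\Q .
\]
The endomorphism $u$ of $\widehat F$ is the identity on $F$. Thus $u-1$ factors through the divisible group $\widehat F/F$, and so it is zero. The Mayer--Vietoris sequence of the pullback defining $\rho$ and the exact sequence
\[
0\to F\to(F\otimes\Q)\oplus\widehat F\to\widehat F\otimes\Q\to0
\]
now show that $K(F,n)\to\rho(\Z[K(F,n)])$ is an equivalence.

For connected $X$, the second equivalence and the description of the unit follow from the left square of \eqref{squares} and Proposition \ref{witt}.

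For the general case, extend $\rho$ by left Kan extension along $\cC^0\subset\cC$. Let $X$ have components $X_i$. By Lemma \ref{components} and adjunction,
\[
\Map(\Z[Y],\Z[X])\simeq\coprod_i\Map(\Z[Y],\Z[X_i])
\]
for connected $Y$. So the slice of $\cC^0$ over $\Z[X]$ is the disjoint union of the slices over the objects $\Z[X_i]$, and $\rho(\Z[X])\simeq\coprod_i\rho(\Z[X_i])$. All the functors of $X$ in the statement thus preserve disjoint unions, that is, they are left Kan extended from $\Nil^0$. The natural equivalences extend with them.
\end{proof}

The following corollary contains Mandell's main theorem and the formula of his Theorem B, stated for coalgebras and without finite type hypotheses.

\begin{corollary}\label{mandell}
Two nilpotent spaces, and more generally two diagrams of nilpotent spaces of the same shape, are equivalent if and only if their integral chains are equivalent as (diagrams of) $E_\infty$-coalgebras. For any space $Y$ and any nilpotent space $X$,
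\[
\Map_{\cCAlg}(\Z[Y],\Z[X])\simeq\Map(Y,X\times_{\widehat X}L\widehat X).
\]
\end{corollary}

\begin{proof}
Apply $\rho$ for the first statement, and use adjunction for the second.
\end{proof}

Let $\mathrm{Fr}$ be the left Kan extension of $\pt_\bW$ from $\cC^0$ to $\cC$, a functor to spaces with $\Gamma$-action. Let $\cC^\varphi$ be the $\infty$-category of triples $(C,Z,\alpha)$, where $C\in\cC$, $Z$ is a space with trivial action, and $\alpha:Z\simeq\mathrm{Fr}(C)$ is an equivariant equivalence. By Proposition \ref{witt}, $X\mapsto(\Z[X],\widehat X)$ defines a functor $\Nil\to\cC^\varphi$.

\begin{corollary}\label{full}
The functor $\Nil\to\cC^\varphi$ is fully faithful.
\end{corollary}

\begin{proof}
By Lemma \ref{components} it suffices to consider connected $Y$ and $X$. The space of maps between their images is
\[
\Map(Y,\pt_\Z(X))\times_{\Map(\widehat Y,L\widehat X)}\Map(\widehat Y,\widehat X).
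\]
The map $Y\to\widehat Y$ is a mod $p$ homology equivalence for all $p$, so we may replace $\widehat Y$ by $Y$ in this formula. By Theorem \ref{retraction} the result is the space of maps from $Y$ to $(X\times_{\widehat X}L\widehat X)\times_{L\widehat X}\widehat X\simeq X$.
\end{proof}

\section{Recovering a space from the cobar construction}

We first recall how a flat $\cO$-coalgebra $C$ determines an object $\Psi(C)\in\cCAlg$. This is a standard rectification by a bar construction. Let $\mathcal P$ be the symmetric monoidal dg category of finite sets with
\[
\mathcal P(I,J)=\bigoplus_{f:I\to J}\ \bigotimes_{j\in J}\cO(f^{-1}j).
\]
The map from $\mathcal P$ to the linearization $\Z\Fin$ of the category of finite sets is a quasi-isomorphism on morphism complexes, and $J\mapsto C^{\otimes J}$ is a contravariant dg functor on $\mathcal P$. The two-sided bar construction
\[
I\mapsto B(\Z\Fin(I,-),\mathcal P,C^{\otimes-})
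\]
is a functor from $\Fin^{op}$ to flat complexes, and the shuffle map makes it lax symmetric monoidal. Its value at $I$ is quasi-isomorphic to $B(\mathcal P(I,-),\mathcal P,C^{\otimes-})\simeq C^{\otimes I}$, compatibly with the monoidal structure maps. It therefore defines a symmetric monoidal functor $\Fin^{op}\to\cD$, that is, an object $\Psi(C)$ of $\cCAlg$. The construction is functorial, and the underlying complex of $\Psi(C)$ is naturally equivalent to $C$.

Since $\cO(0)=\Z$, the unit $\Z$ is a terminal $\cO$-coalgebra. A monoid $H$ in $\cO$-coalgebras thus has a nerve $H^{\otimes\bullet}$. For a pointed path connected space $(X,b)$ define
\[
H(X,b)=\Psi\big((\cobar Q_\Delta(\Sing(X,b)))^{\otimes\bullet}\big).
\]

\begin{lemma}\label{compare}
There is a natural equivalence $H(X,b)\simeq\Z[(\Omega^M_bX)^\bullet]$. In particular $H(X,b)$ is an $E_\infty$-bialgebra.
\end{lemma}

\begin{proof}
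By Theorem \ref{cobar}(2), Adams' map followed by the cross product is a levelwise quasi-isomorphism of simplicial $\cO$-coalgebras from the nerve of the cobar construction to $S^\square((\Omega^M_bX)^\bullet)$. The functor $\Psi S^\square$ inverts weak equivalences, preserves homotopy colimits, and sends a point to $\Z$, since all of this can be checked on underlying complexes. It is therefore equivalent to $\Z[-]$.
\end{proof}

Let $\cH$ be the full subcategory of $E_\infty$-bialgebras equivalent to some $H(X,b)$. For a pointed path connected space $Y$, let $Y^c$ be the classifying space of the componentwise completion of $\Omega Y$. There is a natural map $Y\to Y^c$, which is an isomorphism on $\pi_1$. We can now prove our strengthening of the theorem of Rivera and Zeinalian.

\begin{theorem}\label{main}
Let $(X,b)$ and $(Y,c)$ be arbitrary pointed path connected spaces.
\begin{enumerate}
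\item Applying $\rho$ levelwise to the integral cobar construction $H(X,b)$ yields the nerve of $\Omega^M_bX$, naturally in $(X,b)$. Hence there is a functor $\beta$ from $\cH$ to pointed spaces with a natural equivalence $\beta(H(X,b))\simeq X$.
\item The space of maps of $E_\infty$-bialgebras is
\[
\Map(H(X,b),H(Y,c))\simeq\Map_*(X,\,Y\times_{Y^c}LY^c).
\]
\item The functor $H$ lifts to a fully faithful functor from the $\infty$-category of pointed connected spaces to simplicial objects of $\cC^\varphi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The components of each $(\Omega^M_bX)^n$ are simple spaces, and so they are nilpotent. By Lemma \ref{compare}, the objects of $\cH$ are simplicial objects of $\cC$. By Theorem \ref{retraction}, there is a natural equivalence $\rho(H(X,b))\simeq(\Omega^M_bX)^\bullet$. Define $\beta$ by applying $\rho$ levelwise and taking the realization, pointed by the contractible space in degree zero. The realization of $(\Omega^M_bX)^\bullet$ is $X$. This proves (1).

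For (2), put $G=\Omega Y$. The functors $Z\mapsto\widehat Z$ and $Z\mapsto L\widehat Z$ preserve finite products. By adjunction and Theorem \ref{retraction}, the left side is therefore the space of monoid maps from $\Omega X$ to $G\times_{\widehat G}L\widehat G$. This monoid is the loop space of $Y\times_{Y^c}LY^c$. Since $X$ is connected, we obtain the right side.

The functor $X\mapsto(\Omega X)^\bullet$ from pointed connected spaces to simplicial objects of $\Nil$ is fully faithful. So (3) follows from Corollary \ref{full}.
\end{proof}

\begin{corollary}\label{zigzag}
Two $0$-reduced Kan complexes $S$ and $S'$ are homotopy equivalent if and only if $\cobar Q_\Delta(S)$ and $\cobar Q_\Delta(S')$ are joined by a zig-zag of quasi-isomorphisms of monoids in flat $\cO$-coalgebras.
\end{corollary}

\begin{proof}
A homotopy equivalence gives such a quasi-isomorphism by Theorem \ref{cobar}. Conversely, by flatness a zig-zag induces levelwise quasi-isomorphisms of nerves. If $x$ is the vertex of $S$, then $S\to\Sing(|S|,x)$ induces an $\Omega$-quasi-isomorphism by Theorem \ref{cobar}(1), and likewise for $S'$. Applying $\Psi$ gives $H(|S|,x)\simeq H(|S'|,x')$. Now apply $\beta$.
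\end{proof}

\begin{remark}
The functor $H$ is not full, so the additional datum in Theorem \ref{main}(3) is needed. For $X=S^1$ and $Y=\mathbb{CP}^\infty$ there is a single homotopy class of pointed maps. On the other hand $Y\times_{Y^c}LY^c\simeq Y\times K(\widehat\Z,1)$, so the homotopy classes of bialgebra maps form a copy of $\widehat\Z$.
\end{remark}

\section{Zig-zags of $\Omega$-quasi-isomorphisms}

We now turn to the conjectures of \cite{RWZ22}. For a simplicial set $S$, let $\Z S$ be the simplicial cocommutative coalgebra in which the simplices are group-like.

\begin{theorem}\label{flat}
Two $0$-reduced Kan complexes $S$ and $S'$ are homotopy equivalent if and only if $\Z S$ and $\Z S'$ are joined by a zig-zag of $\Omega$-quasi-isomorphisms of flat connected simplicial cocommutative coalgebras.
\end{theorem}

\begin{proof}
One direction is Theorem \ref{cobar}(1). For the other, we extend the structure of Theorem \ref{cobar}(2) from simplicial sets to simplicial coalgebras.

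Let $\mathcal R$ be a small full subcategory of the category of cocommutative coalgebras which contains $\Z$ and all terms of the coalgebras in the zig-zag, and which is closed under tensor products. The tensor product is the categorical product in $\mathcal R$, and $\Z$ is terminal. For a presheaf of abelian groups $P$ on $\mathcal R$ put
\[
\lambda(P)=\int^{E\in\mathcal R}P(E)\otimes E .
\]
The functor $\lambda$ preserves colimits and sends $\Z\Hom(-,E)$ to $E$. It is symmetric monoidal for the pointwise tensor product, because
\[
\Z\Hom(-,E)\otimes\Z\Hom(-,E')\cong\Z\Hom(-,E\otimes E').
\]
Hence $\lambda$ sends presheaves of $\cO$-coalgebras to $\cO$-coalgebras.

Let $C$ be a coalgebra in the zig-zag. Then $E\mapsto S_E:=\Hom(E,C_\bullet)$ is a presheaf of $0$-reduced simplicial sets. The functor $\lambda$ sends the diagonal of $\Z\Hom(-,C_n)$ to the coproduct of $C_n$, so $\lambda(Q_\Delta(S_-))\cong Q_\Delta(C)$ as dg coalgebras. Since $\lambda$ preserves sums and tensor products, we obtain a simplicial $\cO$-coalgebra
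\[
N_\bullet(C)=\lambda\big((\cobar Q_\Delta(S_-))^{\otimes\bullet}\big),
\]
natural in $C$, whose underlying complex in degree $n$ is $(\cobar Q_\Delta(C))^{\otimes n}$. These complexes are flat, because normalized chains are a direct summand of unnormalized chains. So $N_\bullet$ takes the maps in the zig-zag to levelwise quasi-isomorphisms.

For $C=\Z S$, the composites $E\to\Z\to\Z S_n$ given by the simplices of $S$ define a map from the constant presheaf $S$ to $S_-$. It induces a map of simplicial $\cO$-coalgebras $(\cobar Q_\Delta(S))^{\otimes\bullet}\to N_\bullet(\Z S)$, which is the identity on underlying complexes. The same holds for $S'$. The nerves of the two cobar constructions are thus joined by levelwise quasi-isomorphisms of flat simplicial $\cO$-coalgebras. We conclude as in Corollary \ref{zigzag}.
\end{proof}

The conjecture is stated in \cite{RWZ22} without a flatness hypothesis. In that form it is false. We use Rector's theorem that there are uncountably many homotopy types of connected spaces $Y$ with $\Omega Y\simeq S^3$ \cite{Rec71}.

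\begin{proposition}\label{nonflat}
There is a connected simplicial cocommutative coalgebra $E$ such that every connected space $Y$ with $\Omega Y\simeq S^3$ is represented by a $0$-reduced Kan complex $S$ admitting an $\Omega$-quasi-isomorphism $\Z S\to E$.
\end{proposition}

\begin{proof}
Let $K$ be the simplicial abelian group with normalized complex $\Z[4]$. Let $P$ be the simplicial abelian group whose normalized complex is the identity map of $\Q/\Z$, placed in degrees $4$ and $3$. There is a surjection $P\to K\otimes\Q/\Z$ whose kernel $P'$ has normalized complex $(\Q/\Z)[3]$.

Let $I\subset\Q K$ be the kernel of the counit. It is spanned by the elements $\langle x\rangle=[x]-[0]$ and has reduced coproduct $\langle x\rangle\mapsto\langle x\rangle\otimes\langle x\rangle$. Map $I$ to $K\otimes\Q/\Z$ by $q\langle x\rangle\mapsto x\otimes q$, and put
\[
J=I\times_{K\otimes\Q/\Z}P .
\]
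In each degree $J$ is an extension of the rational vector space $I$ by the divisible torsion group $P'$. So $J$ is divisible, $J\otimes P'=0$, and $J^{\otimes r}\cong I^{\otimes r}$ for $r\ge2$. The composite $J\to I\to I\otimes I\cong J\otimes J$ is thus a coassociative and cocommutative reduced coproduct. It makes $E=\Z\oplus J$ a connected simplicial cocommutative coalgebra.

Write $\overline\cobar$ for the augmentation ideal of the cobar construction. Since $J$ and $I$ have the same higher tensor powers, there is an exact sequence of complexes
\[
0\to(\Q/\Z)[2]\to\overline\cobar Q_\Delta(E)\to\Q\otimes\overline\cobar Q_\Delta(K)\to0 .
\]
By Adams' theorem the homology of the last term is $\widetilde H_*(K(\Z,3);\Q)$. This is a copy of $\Q=H_4(K;\Q)$ in degree $3$, represented by words of length one. By the definition of $J$, the connecting homomorphism is, up to sign, the projection $\Q\to\Q/\Z$. Hence the homology of $\overline\cobar Q_\Delta(E)$ is concentrated in degree $3$, where it maps isomorphically onto $\Z\subset\Q$.

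Now let $\Omega Y\simeq S^3$. Then $Y$ is $3$-connected and $H_4(Y)\cong\Z$. Represent $Y$ by a Kan complex $S$ with no non-degenerate simplices in dimensions $1,2,3$, and choose $f:S\to K$ inducing an isomorphism on $H_4$. The formula $[y]-[*]\mapsto(\langle f(y)\rangle,0)$ defines a map of simplicial coalgebras $\Z S\to E$. The homology of $\overline\cobar Q_\Delta(S)$ is $\widetilde H_*(S^3)$. In degree $3$ it is $H_4(S)$, which also maps isomorphically onto $\Z\subset\Q$. So $\Z S\to E$ is an $\Omega$-quasi-isomorphism.
\end{proof}

We end by explaining why Corollary \ref{zigzag} requires structure on the cobar constructions of the intermediate objects. In the next statement operads have no operations of arity zero, and they act on the positive degree part $\overline C$ of a connected coalgebra $C$. Let $As\to\mathcal E\to\mathcal X$ be any factorization of the map from the associative operad to the surjection operad \cite{BF04} in which the second map is a quasi-isomorphism and the first is a cofibration. By a cofibration we mean a map with the left lifting property for surjective quasi-isomorphisms of dg operads. Then $\mathcal E$ acts naturally on normalized chains, extending the Alexander--Whitney coproduct.

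\begin{proposition}\label{naive}
There are $0$-reduced Kan complexes $S$ and $S'$, which are not homotopy equivalent, and $\Omega$-quasi-isomorphisms $Q_\Delta(S)\to C\leftarrow Q_\Delta(S')$ of connected, degreewise free $\mathcal E$-coalgebras.
\end{proposition}

\begin{proof}
Let $G$ be a nontrivial acyclic group. For a pointed simply connected space $Z$ put $X_Z=(BG\times Z)/(*\times Z)$. This space is acyclic, and its universal cover is equivalent to a nonempty wedge of copies of $\Sigma Z$. Let $S$ and $S'$ represent $X_Z$ for $Z=\Sigma\mathbb{CP}^2$ and $Z=S^3\vee S^5$. Their universal covers are distinguished by $Sq^2$.

The functor $\Z[\Omega-]$ from pointed connected spaces to augmented algebras preserves homotopy pushouts and sends products to tensor products. So $\Z[\Omega X_Z]$ depends only on $G$ and on the augmented algebra $\Z[\Omega Z]$. By the Bott--Samelson theorem, the latter is free on generators of degrees $2$ and $4$ for both choices of $Z$. By Theorem \ref{cobar}, the augmented dg algebras $\cobar Q_\Delta(S)$ and $\cobar Q_\Delta(S')$ are weakly equivalent. The first is cofibrant, so there is a quasi-isomorphism from it to the second. Factor the resulting map
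\[
\cobar Q_\Delta(S)*\cobar Q_\Delta(S')\to\cobar Q_\Delta(S')
\]
out of the free product as a free extension to a non-negatively graded augmented dg algebra $A$, followed by a quasi-isomorphism.

Let $C$ be the bar construction of $A$. Since $\cobar C\to A$ is a quasi-isomorphism, the adjoint maps $Q_\Delta(S)\to C\leftarrow Q_\Delta(S')$ are $\Omega$-quasi-isomorphisms of dg coalgebras. By flatness they are quasi-isomorphisms \cite[Section 2.3]{RWZ22}. So $\overline C$ is an acyclic complex of free groups, and it is contractible. The inclusion of $U=\overline{Q_\Delta(S)}\oplus\overline{Q_\Delta(S')}$ in $\overline C$ is degreewise split, as one sees by projecting onto the generators of $A$.

Consider the operad whose operations of arity $r$ are the maps $\overline C\to\overline C^{\otimes r}$ which carry $U$ into $U^{\otimes r}$. Its restriction map to the coendomorphism operad of $U$ is surjective. The kernel in arity $r$ is $\Hom(\overline C/U,\overline C^{\otimes r})$, which is acyclic. The coassociative structure on $\overline C$ and the $\mathcal E$-structure on $U$ form a lifting problem for $As\to\mathcal E$ against this restriction map. A lift is the required $\mathcal E$-structure on $C$.
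\end{proof}

\end{document}
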